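\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\DeclareFontEncoding{OT2}{}{}
\newcommand{\textcyr}[1]{{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont #1}}
\newcommand{\Sha}{{\mbox{\textcyr{Sh}}}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
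\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fr}{\operatorname{Fr}}

\newenvironment{Proof}[1][Proof]{\par\noindent{\sc #1:}}{\hspace*{\fill}\nobreak$\Box$\vspace{3mm}\par}
\newenvironment{Remark}{\vspace{3mm}\par\noindent{\sc Remark:}}{\vspace{3mm}\par}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a product of pointed curves over $\Q$ whose Albanese variety is modular and has no repeated isogeny factor. We show that the Brauer-Manin obstruction is the only obstruction to weak approximation in the Albanese kernel of $X$, at every odd prime and, under a local condition, at $2$. No finiteness of Tate-Shafarevich groups is assumed. This proves the conjecture of Colliot-Th\'el\`ene, Sansuc, Kato and Saito on zero-cycles in full for varieties such as the surface of general type $X_0(23)\times X_0(29)$. The cycles come from Heegner points, whose local behavior we prescribe by means of a Grunwald-Wang type theorem for points on dihedral twists of an abelian variety.
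\end{abstract}

\title[A Grunwald-Wang type theorem for zero-cycles]{A Grunwald-Wang type theorem for zero-cycles on products of modular curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Motivation}
The theorem of Grunwald and Wang produces abelian extensions of a number field with prescribed completions at finitely many places. Lang and Tate conjectured the corresponding statement for torsors under an abelian variety $A$, and Creutz \cite{Creutz} proved it. The dual objects, the points of $A$, are far more rigid. Local points can be approximated by global ones only if they are orthogonal to the Weil-Ch\^atelet group of the dual variety. By Cassels and Tate, the converse holds when $\Sha(A)$ is finite.

Colliot-Th\'el\`ene and Sansuc \cite{CTS,CT} and Kato and Saito \cite{KS} conjectured that zero-cycles on any smooth projective variety $X$ follow the same pattern. We work over $\Q$ and use the formulation in \cite{Wittenberg}. Fix a prime $p$ and write $\widehat G=\varprojlim G/p^mG$. The Brauer-Manin pairing gives a complex
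\begin{equation*}
\widehat{\CH_0}(X)\to\prod_v\widehat{\CH_0}(X_{\Q_v})\to\Hom(\Br(X)[p^\infty],\Q/\Z)\,,\tag{$E_p$}
\end{equation*}
where the group at the real place is taken modulo norms from $\C$. {\em Conjecture $(E)$} asserts that $(E_p)$ is exact for every $p$.

The conjecture holds for curves whose Jacobian has finite Tate-Shafarevich group \cite{Saito,Wittenberg}, and it propagates along many fibrations with rationally connected fibers \cite{HW}. None of these varieties carries a nonzero holomorphic $2$-form. Once there is such a form, the kernel $\cT(X)$ of the Albanese map on zero-cycles of degree zero is expected to be finite, and it is difficult to exhibit nonzero elements of it. Yet the conjecture predicts that there are enough of them to account for all of the local ones.

\begin{Question}
\label{Question1}
Let $X$ be a product of curves. Is the complex
\begin{equation*}
\widehat\cT(X)\to\prod_v\widehat\cT(X_{\Q_v})\to\Hom(\Br(X)[p^\infty],\Q/\Z)\tag{$E'_p$}
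\end{equation*}
exact?
\end{Question}

For products of elliptic curves and related K3 surfaces this has been studied by Gazaki and Hiranouchi \cite{GH}, Gazaki and Koutsianas \cite{GK}, Gazaki and Love \cite{GL} and Wills \cite{Wills}. They obtain evidence at particular primes $p$, by showing that the local groups vanish or by lifting local cycles with explicit points. Colliot-Th\'el\`ene, Scavia and Skorobogatov \cite{CTSS} prove the Hasse principle for zero-cycles of degree one on certain quotients of products of hyperelliptic curves, assuming the finiteness of Tate-Shafarevich groups.

Elements of $\cT(C_1\times C_2)$ are norms of products of points on the two Jacobians over finite extensions. So question \ref{Question1} leads to a Grunwald-Wang problem for points.

\begin{Question}
\label{Question2}
Given points of an abelian variety at finitely many places, is there a twist of the variety, trivial at these places, with a global point approximating them?
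\end{Question}

\subsection{Statement of results}
Call an abelian variety over $\Q$ {\em modular} if it is isogenous to a product of varieties $A_f$ attached to newforms of weight $2$ and trivial character. Call it {\em multiplicity free} if these factors are pairwise nonisogenous over $\Q$. Curves are smooth, projective and geometrically connected.

\begin{Theorem}[weak approximation for zero-cycles]
\label{main}
Let $X=C_1\times\dots\times C_r$, where the $C_i$ are curves over $\Q$ with rational points and with Jacobians $J_i$. Suppose $A=\prod J_i$ is modular and multiplicity free.
\begin{enumerate}
\item The complex $(E'_p)$ is exact for every odd prime $p$.
\item It is exact for $p=2$ if at each prime at most one $J_i$ has bad reduction, and at most one $J_i(\R)$ is disconnected.
\item In either case, if $\Sha(A/\Q)[p^\infty]$ is finite, then $(E_p)$ is exact.
\end{enumerate}
\end{Theorem}

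Nothing is assumed about $A[p]$. It may be reducible, and the $J_i$ may be congruent modulo $p$, in which case transcendental Brauer classes can obstruct. This is what allows us to prove the whole conjecture for a given variety.

\begin{Theorem}
\label{modularcurves}
Let $N_1,\dots,N_r$ be distinct primes and $X=\prod X_0(N_i)$. Then $(E'_p)$ is exact for every $p$. If all newforms of weight $2$ on the groups $\Gamma_0(N_i)$ have analytic rank at most one, then conjecture $(E)$ holds for $X$. In particular, it holds for the surface of general type $X_0(23)\times X_0(29)$.
\end{Theorem}

We have not found in the literature any variety with a nonzero holomorphic $2$-form for which conjecture $(E)$ was known. The method also reaches varieties which are not products.

\begin{Theorem}
\label{others}
Let $p$ be odd, and let $C/\Q$ be a curve of genus $g$ with a rational point whose Jacobian $J$ is modular and multiplicity free.
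\begin{enumerate}
\item $(E'_p)$ is exact for $\Sym^nC$ if $p>n$, and for $J$ if $p>g$.
\item If $g=2$, then $(E_p)$ is exact for the Kummer K3 surface of $J$. The same holds for the Kummer surface of a product of two nonisogenous elliptic curves over $\Q$.
\end{enumerate}
\end{Theorem}

These results rest on the following answer to question \ref{Question2}. It involves a class of CM extensions, called admissible, and a quadratic function $q$ of local points which expresses a reciprocity law. Both are defined in section \ref{Preliminaries}.

\begin{Theorem}[Grunwald-Wang for points]
\label{points}
Let $A/\Q$ be modular and multiplicity free, $p$ any prime and $K/F$ admissible. Let $W$ be a finite set of primes of $F$ inert in $K$, and let $u_w\in A(K_w)$ be points with $\sum_{w\in W}q(u_w)=0$. For every $m$ there are a ring class character $\rho$ of $K$, trivial at $W$ and of order divisible by $p^3$, and a point $\gamma$ in the $\rho$-eigenspace of $A(K(\rho))\otimes\Z_p[\rho]$ such that
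\[ \gamma\equiv(\zeta-1)u_w \pmod{p^m} \]
at some place above each $w\in W$. Here $\zeta$ generates the $p$-part of the image of $\rho$.
\end{Theorem}

The multiplicity hypothesis is a real limitation of the method. In particular, we prove nothing about the square of an elliptic curve.

Several ideas in the proof have antecedents. \c{C}iperiani and Wiles \cite{CW} used Heegner points in towers to turn Selmer classes into points. Twisting until a Selmer group is generated by a chosen class is the basis of Swinnerton-Dyer's method (see \cite{CTSS} and its references). Our auxiliary primes combine the transverse conditions of Mazur and Rubin \cite{MR} with the doubling argument of Khare, Larsen and Ramakrishna \cite{KLR}. The induction in proposition \ref{lifting} was suggested by the combinatorial principle of Smith \cite{Smith}, which Demeio \cite{Demeio} has applied to the Grunwald problem. Its role here is to prescribe local behavior exactly, to all orders in a $p$-power tower, with no condition on the residual representation.

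\subsection{Organization}
Section \ref{Preliminaries} collects the results we quote and defines the reciprocity law. In section \ref{LocalGlobal} we construct cohomology classes that are trivial at a given set of places, and compute how classes vary to first order under twisting. In section \ref{WeakApproximation} we prescribe their variation to all orders; the outcome is theorem \ref{Selmer}. Section \ref{Applications} converts these classes into points and then into zero-cycles, and contains the proofs of the four theorems above.

\section{Preliminaries}
\label{Preliminaries}

Throughout, $p$ is a prime and $A/\Q$ is nonzero, modular and multiplicity free. The algebra $E=\End(A)\otimes\Q$ is a product of totally real fields. Let $T=T_pA$ and $T'=O_ET\subset T\otimes\Q$. Then $T'$ is free of rank $2$ over $O_E\otimes\Z_p$, with cyclotomic determinant. By Faltings \cite{Faltings}, the image $\Gamma$ of $G_\Q$ in $\operatorname{Aut}(T)$ spans a subring of finite index in $\End_{O_E\otimes\Z_p}(T')$. For $\iota:E\to\bar\Q_p$, the corresponding two-dimensional representation is denoted $V_\iota$. We write $\HH^1_f$ for the Bloch-Kato subspace \cite{BK}, and also for its preimage in the cohomology of a lattice.

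\subsection{Duality}
Let $X$ be a finite $p$-primary Galois module over a number field $F$, with Cartier dual $X^\vee$. For a finite set of places $\Sigma$, let $\HH^1_\Sigma(X)$ be the group of classes unramified outside $\Sigma$, and $G_\Sigma$ the Galois group of the maximal extension unramified outside $\Sigma$. Suppose $\Sigma$ contains the places above $p\infty$ and those where $X$ ramifies. We use two parts of Poitou-Tate duality \cite[VIII.6]{CON}.
\begin{itemize}
\item[(PT1)] The images of $\HH^1_\Sigma(X)$ and $\HH^1_\Sigma(X^\vee)$ in the local cohomology at $\Sigma$ are exact annihilators under the sum of the Tate pairings $(\,,\,)_v$.
\item[(PT2)] The groups of locally trivial classes in $\HH^2(G_\Sigma,X)$ and $\HH^1(G_\Sigma,X^\vee)$ are dual. The same holds for $G_F$ and the set of all places.
\end{itemize}

\subsection{Symbols}
For abelian varieties $A_1,\dots,A_r$ over a field $k$, let $\cM(k;A_1,\dots,A_r)$ be their Mackey product (see \cite{RS}). It is generated by multilinear symbols $\{a_1,\dots,a_r\}_{k'/k}$, with $k'/k$ finite and $a_i\in A_i(k')$, subject to the projection formula in each variable. It has norm maps, localization maps and products with rational points.

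Over a nonarchimedean local field, an abelian variety with good reduction has surjective norm maps in unramified extensions. It follows that $\cM(k;A_1,A_2,\dots)$ is $p$-divisible if $k$ is local of residue characteristic other than $p$ and $A_1,A_2$ have good reduction. Indeed, $a_2$ becomes divisible by $p$ in an unramified extension, from which $a_1$ is a norm.

Let $\delta$ denote the Kummer map. For $k'$ finite over $\Q_v$, with $v$ finite, local duality identifies $\HH^2(k',T\otimes T)$ with the $G_{k'}$-coinvariants of $T\otimes T(-1)$. So the cup product defines
\[ s_v:\cM(\Q_v;A,A)\to(T\otimes T(-1))_\Gamma\,,\qquad\{a,b\}_{k'/\Q_v}\mapsto[\delta a\cup\delta b]\,.\]
The values of $s_v$ are torsion. To see this, note that a $G_{k'}$-equivariant map from $T\otimes\Q$ to its Cartier dual preserves $\HH^1_f$, and that the two spaces $\HH^1_f$ are orthogonal \cite[3.8, 3.11]{BK}.

\subsection{CM points}
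\label{CM}
Let $F$ be totally real. By \cite[Theorem 1.2]{Dieulefait}, each newform $f$ occurring in $A$ has a base change to $F$. Let $\mathfrak N_f$ be its conductor and $a_\q\in E$ its Hecke eigenvalues.

\begin{Definition}
A totally imaginary quadratic extension $K/F$, with character $\eta$, is {\em admissible} if
\begin{enumerate}
\item $[F:\Q]$ is odd and $K$ is linearly disjoint from $\Q(A[p^\infty])$;
\item $K/F$ is unramified above the primes of bad reduction of $A$, and $\eta(\mathfrak N_f)=1$ for all $f$.
\end{enumerate}
\end{Definition}

Fix such an extension. The signs $(-1)^{[F:\Q]}\eta(\mathfrak N_f)$ are all $-1$, and the following results apply to ring class characters $\chi$ of $K$.
\begin{itemize}
\item[(CV)] \cite[Theorem 1.5]{CV} Let $\mathfrak l$ be a prime of $F$, prime to $\mathfrak N_f$ and unramified in $K$. For all large $n$ there is a $\chi$ of conductor $\mathfrak l^n$, trivial on the torsion subgroup of $\Gal(K[\mathfrak l^\infty]/K)$, with $L'(f/K,\chi,1)\ne0$.
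\item[(GZ)] \cite[Chapter 1]{YZZ} Suppose the sign of $L(f/K,\chi,s)$ is $-1$. Then $L'(f/K,\chi,1)\neq0$ if and only if there are a map $\varphi$ from a Shimura curve over $F$ to $A_f$, killing the Hodge class, and a point with CM by $K$ whose image has nonzero $(f,\chi)$-component. In particular, nonvanishing is preserved by conjugating the pair $(f,\chi)$.
\item[(N)] \cite[Theorem 3.2]{Nekovar} Suppose such a component is nonzero and $A_f$ does not acquire CM over a quadratic extension of $F$ inside $K(\chi)$. Then the corresponding component of $A_f(K(\chi))$ has rank one, and that of $\Sha(A_f/K(\chi))$ is finite.
\end{itemize}
In the situation of (N), the corresponding spaces $\HH^1_f(K,V_\iota\otimes\chi^{\pm1})$ are lines spanned by points. The condition on CM will always hold, because our fields $K(\chi)$ will be linearly disjoint from $F(A[p^\infty])$ over $F$.

Now fix a finite set $W$ of primes of $F$ inert in $K$. Choose a large prime $\ell\equiv3\bmod4$ which splits completely in $F(\sqrt p)$, and a prime $\mathfrak l$ above it. The characters in (CV) factor through $\Z_\ell$, so those of a given large conductor are conjugate over every Hecke field in $E$. We obtain a single nontrivial ring class character $\chi_0$ of $\ell$-power order, unramified at $W$, with $L'(f/K,\chi_0,1)\ne0$ for all $f$ and all their conjugates. Fix maps $\varphi$ and CM points as in (GZ) for these pairs.

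Let $\Delta$ be the image of $\chi_0$, let $O=\Z_p[\chi_0]$ and let $\cO=O_E\otimes O$. The ring $\cO$ is a product of discrete valuation rings. Two features of $\chi_0$ will be used repeatedly.
\begin{itemize}
\item The order of $p$ modulo $\ell$ is odd, so $(\chi_0,\chi_0^{-1})$ maps $\Z_p[\Delta]$ onto $O\times O$.
\item $K(\chi_0)$ and $K(A[p^\infty])$ are linearly disjoint over $K$. Indeed, $\Gal(K/F)$ acts on the Galois group of their intersection both trivially and by inversion.
\end{itemize}

Finally, fix a finite set $S$ of places of $F$. We require that it contain $W$, the places above $p\infty$ and above the bad primes of $A$, and those ramified in $K(\chi_0)$. We also require that outside $S$ the quaternion algebras of the maps $\varphi$ are split, and that their level subgroups are maximal and contain the local units of $K$.

\subsection{Dihedral modules and a reciprocity law}
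A {\em dihedral cocycle} with values in an abelian group $Z$ is a continuous cocycle $G_F\to Z(\eta)$. When $Z$ is finite, its restriction to $G_K$ is a ring class character. We extend $\chi_0$ to a dihedral cocycle with values in $\Delta$.

Given an $O$-algebra $D$ and a dihedral cocycle $\rho$ with values in $D^\times$, let $G_F$ act on $De_+\oplus De_-$ by $ge_\pm=\rho(g)^{\pm\eta(g)}e_{\pm\eta(g)}$, and put
\[ N_D=T\otimes(De_+\oplus De_-)\,,\qquad N'_D=T'\otimes(De_+\oplus De_-)\,.\]
We use the same notation for $D$-modules in place of $D$. For $D=O$ we take $\rho=\chi_0$. The operator $\eps=\operatorname{diag}(1,-1)$ satisfies $\eps g=\eta(g)g\eps$.

Let $\cC$ be the quotient of $(T\otimes T(-1))_\Gamma$ by the classes of the tensors $a\otimes b+b\otimes a$. There is an equivariant alternating $D$-bilinear pairing $\beta:N_D\times N_D\to\cC(1)\otimes D$ for which the two summands are isotropic and $\beta(ae_+,be_-)=[a\otimes b]$. Consider the central extension of $N_D$ by $\cC(1)\otimes D$ generated by the two summands, with commutator $\beta$. Since $G_F$ permutes the summands, it acts on this extension. For $D$ finite, the connecting map followed by $\inv_v$ gives
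\[ q_v:\HH^1(F_v,N_D)\to\cC\otimes D\,.\]
Write $B_v(t,t')=\inv_v\beta(t\cup t')$. These maps are functorial in $D$ and have the following properties.
\begin{itemize}
\item[(q1)] $q_v(t+t')=q_v(t)+q_v(t')-B_v(t,t')$, and $q_v(rt)=r^2q_v(t)$ for $r\in D$.
\item[(q2)] $q_v$ vanishes on classes coming from a local submodule $X_+e_+\oplus X_-e_-$ on which $\beta=0$. It vanishes on unramified classes if $v\nmid p$ and $N_D$ is unramified at $v$.
\item[(q3)] $\sum_vq_v(\xi)=0$ for $\xi\in\HH^1(F,N_D)$.
\end{itemize}
The first formula in (q1) is due to Zarhin \cite[Proposition 2.9]{PR}. The second holds because multiplication by $r$ lifts to the extension. In (q2), the extension splits over the submodule in the first case and is unramified in the second. Property (q3) is the reciprocity law for the Brauer group. If $\rho$ is multiplied by the coboundary of $r\in D^\times$, then $\operatorname{diag}(r,r^{-1})$ identifies the new module with the old one, compatibly with all this structure.

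For $w\in W$, the cocycle $\chi_0$ is a coboundary on $G_{F_w}$, because inert primes split completely in ring class fields in which they are unramified. So $\HH^1(F_w,N_O)=\HH^1(K_w,T)\otimes O$. A point $u\in A(K_w)$ gives a class $[u]$ in this group. Passing to the limit in $q_w$ gives an element $q(u)\in\cC$, which depends only on $u$ and the tower $K_w/F_w/\Q_v$. If $\tau$ generates $\Gal(K_w/F_w)$, then (q1) reads
\begin{equation}
\label{polar}
q(u+u')=q(u)+q(u')-[\delta u\cup\delta(\tau u')]\,,\qquad q(-u)=q(u)\,.
\end{equation}
Taking $u'=-u$ shows that $q(u)$ is torsion.

\section{Local-global principles}
\label{LocalGlobal}

Fix integers $M\ge1$, $d\ge2$ and $\nu>M$, with $\nu$ so large that $((1+x)^{p^\nu}-1)/x\in(p^M,x^d)$. Put
\[ Z=\Z/p^\nu\,,\qquad N=N_{O/p^M}\,,\qquad N'=N'_{O/p^M}\,.\]
A quantity is called {\em bounded} if it is bounded independently of $M$, $d$, $\nu$ and all later choices. We identify $\mu_{p^M}$ with $p^{-M}\Z/\Z$ by means of a fixed root of unity.

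The determinant on $T'$ and the symmetric form with $e_+\cdot e_-=1$ and $e_\pm\cdot e_\pm=0$ give a perfect alternating $\cO$-bilinear pairing on $N'$. Composing it with a generator $\lambda$ of the $\cO$-module $\Hom(\cO,\Z_p)$ identifies $N'$ with its dual. Let $U_v\subset\HH^1(F_v,N')$ be the image of $\HH^1_f(F_v,N'_O)$. It is isotropic.

\subsection{Classes trivial on $S$}

\begin{Lemma}
\label{active}
Let $n=2\dim A$. There is a set $Q$ of $3n$ primes outside $S$, split completely in $K(\chi_0,\mu_{p^\nu})$, at which $N$ and $N'$ are trivial modules, and there are Frobenius elements $\Fr_\q$ and tame inertia generators $\sigma_\q$ with the following properties.
\begin{enumerate}
\item $\ord_p(\iota(a_\q)-2)$ is at most a constant which depends on $M$, but not on $d$ or $\nu$.
\item There is a class $\xi_0\in\HH^1_{S\cup Q}(N)$, trivial on $S$, such that $\xi_0(\Fr_\q)=0$ for all $\q\in Q$, and the $\xi_0(\sigma_\q)$ lie in and generate the $O$-module $T\otimes(O/p^M)e_+$.
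\item The group
\[ \cS=\{w\in\HH^1_{S\cup Q}(N')\;:\;w_v\in U_v\ (v\in S),\ w(\Fr_\q)=0\ (\q\in Q)\}\]
is the direct sum of $(\cO/p^M)^{4n+1}$ and a module of bounded order.
\end{enumerate}
\end{Lemma}

\begin{Proof}
Let $L_0/F$ be the splitting field of $N\oplus N'\oplus\mu_{p^{M+1}}$; it contains $K(\chi_0)$. Let $\cR=(\Z/p^M)[\Gal(L_0/F)]$. Let $*$ be the anti-involution of $\cR$ sending $g$ to $g^{-1}$ times the cyclotomic character of $g$. The coefficient of $1$ in $a^*b$ defines a pairing $\langle a,b\rangle$ which identifies $\cR$ with $\cR^\vee$. Let $L_1\supset L_0$ be a finite Galois extension of $F$, unramified outside $S$, which splits every class in $\HH^1_S(\cR)$ and $\HH^1_S(N')$.

Suppose $\q\notin S$ splits completely in $L_1$. Choose $\sigma_\q$ to multiply the $p^M$-th roots of a uniformizer by the fixed root of unity. As $-1$ is a $p^M$-th power in $F_\q$, the Tate pairing on trivial modules is, up to a universal sign,
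\begin{equation}
\label{tame}
(w,w')_\q=\langle w(\sigma_\q),w'(\Fr_\q)\rangle-\langle w(\Fr_\q),w'(\sigma_\q)\rangle\,.
\end{equation}
Since $\HH^1_S(\cR)$ vanishes at $\q$, (PT1) gives a class $\Xi_\q\in\HH^1_{S\cup\{\q\}}(\cR)$, trivial on $S$, with $\Xi_\q(\sigma_\q)=1$. Put $c(\q,\q')=\Xi_{\q'}(\Fr_\q)$. The reciprocity law for $\Xi_\q a$ and $\Xi_{\q'}b$, with $a,b\in\cR$, shows that $c(\q,\q')=c(\q',\q)^*$. Call $c(\q,\q)$ the {\em type} of $\q$.

There is an element $g_0\in G_{L_1(\mu_{p^\infty})}$ whose trace on each $V_\iota$ differs from $2$. Otherwise the identity component of the Zariski closure of this group would be unipotent on some $V_\iota$. It would then have a fixed vector, contradicting the finiteness of torsion over cyclotomic extensions \cite{Ribet}.

Suppose $\q_1,\dots,\q_t$ have been chosen. The closed normal subgroup generated by the $\sigma_{\q_i}$ fixes $L_1(A[p^\infty])$, and the $\Xi_{\q_i}$ map it onto $\cR^t$. By Chebotar\"ev's theorem we can therefore choose a further prime $\q$, split in $L_1(\mu_{p^\nu})$, with $\Fr_\q$ as close to $g_0$ on $T$ as we like, and with all the $c(\q,\q_i)$ prescribed. Closeness to $g_0$ gives (1).

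We cannot prescribe the type of $\q$. So for each $c=c^*$ in $\cR$, choose a power $c^k$ which is idempotent, put $r=1-c^k$, and let $B_c$ be the block diagonal matrix with $n$ blocks
\[ \begin{pmatrix}c&c&r\\c&c&r\\r&r&c\end{pmatrix}.\]
Each time we choose a prime, we prescribe, for every $c$ at once, its entries against the earlier primes of type $c$ to be those in the next row of $B_c$. Eventually some type $c$ has occurred $3n$ times. Let $Q$ consist of these primes, so that $(c(\q,\q'))=B_c$.

The element $c^2-r^2$ is a unit of the commutative ring $\Z[c]\subset\cR$. Hence on any $\cR$-module the kernel of a block consists of the vectors $(y,-y,0)$. For (2), take $\xi_0=\sum_i(\Xi_{\q_{3i-2}}-\Xi_{\q_{3i-1}})y_i$, where the primes of $Q$ are numbered in order and $y_1,\dots,y_n$ is a basis of $T\otimes(O/p^M)e_+$.

For (3), let $\cS_0\subset\HH^1_S(N')$ be the subgroup defined by the $U_v$. Its elements vanish at $Q$, and $w-\sum\Xi_\q w(\sigma_\q)\in\cS_0$ for every $w\in\cS$. Thus $\cS=\cS_0\oplus\ker B_c\simeq\cS_0\oplus N'^{\,n}$. Since $\HH^0(F,N')=0$, the group $\cS_0$ is the $p^M$-torsion in the Bloch-Kato Selmer group of $N'_O\otimes\Q_p/\Z_p$. By (N), that group is the sum of $\cO\otimes\Q_p/\Z_p$ and a finite module.
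\end{Proof}

The group $\Delta$ is normal in $\Gal(L_0/F)$, has order prime to $p$, and has no fixed points on $N^\vee\oplus N'$. So restriction to $L_0$ is injective on $\HH^1(F,N^\vee\oplus N')$. We may therefore fix a finite set $P$ of primes outside $S\cup Q$, split completely in $L_0$, such that
\begin{equation}
\label{detect}
\HH^1_{S\cup Q}(N^\vee\oplus N')\to\prod_{v\in P}\HH^1(F_v,N^\vee\oplus N')\quad\text{is injective.}
\end{equation}
Put $\Sigma=S\cup Q\cup P$.

\subsection{Twists and deformations}

\begin{Definition}
A prime $\q\notin S$ is {\em silent} if it splits completely in $K(A[p],\mu_p)$ and $\chi_0(\Fr_\q)\ne1$. A {\em twist} is a dihedral cocycle $\chi$ with values in $Z$, ramified only at silent primes, together with elements $k_v\in Z$ such that $\chi|_{G_{F_v}}=dk_v$ for $v\in\Sigma$.
\end{Definition}

Twists form a group, and no prime in $\Sigma$ is silent. Fix $s\in G_K$ which acts trivially on $A[p^\infty]$, has $\chi_0(s)\ne1$, and topologically generates a pro-$\ell$ group.

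\begin{Lemma}
There is a dihedral cocycle $\chi_1$ with values in $Z$, locally a coboundary on $S\cup P$ and ramified only at $Q$ and at silent primes, with $\chi_1(\sigma_\q)=1$ and $\chi_1(\Fr_\q)=0$ for $\q\in Q$.
\end{Lemma}

\begin{Proof}
By (PT1) it suffices to show that a class $\kappa$ in the finite group $\HH^1_\Sigma(\mu_{p^\nu}(\eta))$ which vanishes at all silent primes vanishes at $Q$. If $h$ fixes $K(A[p],\mu_{p^\nu},\chi_0)$, then $sh$ is a limit of Frobenius elements at silent primes. So $\kappa(h)=\kappa(sh)=0$. The primes of $Q$ split completely in this field.
\end{Proof}

Fix $\chi_1$, and fix elements trivializing it at the places of $S\cup P$.

\begin{Definition}
A {\em deformation} is a ring $D=(O/p^M)[x,y_1,\dots,y_r]/\mathfrak a$, together with a twist for each variable. Here $\mathfrak a$ is a proper ideal generated by monomials which contains all monomials of degree $d$. We require that $\chi_1+\chi_x,\chi_{y_1},\dots,\chi_{y_r}$ together map the absolute Galois group of $K(A[p^\infty],\chi_0)$ onto $Z^{r+1}$. The modules $N_D$ and $N'_D$ are formed with
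\[ \rho=\chi_0\,(1+x)^{\chi_1+\chi_x}\prod(1+y_i)^{\chi_{y_i}}\,.\]
\end{Definition}

The surjectivity holds automatically for $r=0$. It persists when we add a twist that is totally ramified at a prime where the others are unramified. Let $H_D$ be the kernel of the surjection. Then
\begin{equation}
\label{product}
G_F/H_D=\Gamma\times\bigl((\Delta\times Z^{r+1})\rtimes\{\pm1\}\bigr)\,,
\end{equation}
and the image of $\Z_p[\Delta\times Z^{r+1}]$ consists of all diagonal matrices over $D$.

At $v\in\Sigma$ we use the $k_v$ to identify $N_D$ with the module in which all twists are zero, and in which $\chi_1$ is zero too if $v\notin Q$. So the group
\[ \cV(D)=\bigoplus_{v\in\Sigma}\HH^1(F_v,N_D)\]
and the maps $q=\sum q_v$ and $B=\sum B_v$ on it depend only on the ring $D$. What depends on the twists is the image of $\res:\HH^1_\Sigma(N_D)\to\cV(D)$.

\begin{Lemma}
\label{basic}
Let $D$ be a deformation, $\bb$ a quotient of two monomial ideals of $D$, and $X=N_\bb$ or $N'_\bb$.
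\begin{enumerate}
\item If $Y$ is a subquotient of $X$ or $X^\vee$, then $\HH^0(F,Y)=0$, the map $\HH^1(F,Y)\to\Hom(H_D,Y)$ is injective, and all local cohomology of $Y$ at silent primes vanishes.
\item Let $\Sigma'$ be the union of $\Sigma$ and a finite set of silent primes containing those where $X$ ramifies. A class in $\HH^2(G_{\Sigma'},X)$ which is trivial on $\Sigma$ is zero.
\item If $\xi\in\HH^1_\Sigma(N_D)$ lifts $\xi_0$, then $\xi(H_D)=N_D$.
\end{enumerate}
\end{Lemma}

\begin{Proof}
The normal subgroup $\Delta$ in (\ref{product}) has no cohomology in $Y$. This gives the first two claims of (1). At a silent prime, the composition factors of $Y$ and $Y^\vee$ are unramified and Frobenius has no fixed vector on them. This gives the third.

For (2), by (PT2) we must show that a class in $\HH^1(G_{\Sigma'},X^\vee)$ which is trivial on $P$ is zero. The module $X^\vee$ has a filtration with quotients $N^\vee$ or $N'$, and this filtration splits locally at $P$. So the claim follows by induction from (1) and (\ref{detect}).

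In (3), $Y=\xi(H_D)$ is a $G_F$-submodule, and hence a $D$-submodule. By (1), $\xi$ vanishes in $\HH^1(F,N_D/Y)$. So the image of $Y$ in $N$ contains the $\xi_0(\sigma_\q)$, and is therefore all of $N$. Now apply Nakayama's lemma.
\end{Proof}

By (1), silent primes may be ignored in (PT1) and (q3). In particular $q(\res\xi)=0$ for $\xi\in\HH^1_\Sigma(N_D)$. By (2), a class modulo a monomial ideal lifts to $\HH^1_\Sigma(N_D)$, or to $\HH^1_\Sigma(N'_D)$, as soon as it lifts locally on $\Sigma$.

\subsection{First order variation}
Let $X$ be a direct sum of modules as in lemma \ref{basic}, let $w\in\HH^1_\Sigma(X)$, and let $\chi$ be a twist. By part (2) of that lemma there is a cochain $w_1$ on a suitable $G_{\Sigma'}$ with $dw_1=-\chi\cup\eps w$. Then $w+zw_1$ is a cocycle in $X[z]/z^2$ twisted by $(1+z)^\chi$. Its localization at $v\in\Sigma$ is $w+ze_v$, where $e_v=w_1+k_v\eps w$. For $w'\in\HH^1_\Sigma(X^\vee)$ and $g,h\in H_D$, put
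\begin{align*}
\theta_\chi(w,w')&=\sum_{v\in\Sigma}(e_v,w')_v\,,\\
\theta_{g,h}(w,w')&=\langle\eps w(g),w'(h)\rangle-\langle\eps w(h),w'(g)\rangle\,.
\end{align*}
The first of these is independent of $w_1$ and additive in $\chi$.

\begin{Lemma}
\label{firstorder}
Given $g,h\in H_D$ and finitely many pairs $(w,w')$, there is a twist $\chi$ with $\theta_\chi=\theta_{g,h}$ on all of them. It may be chosen totally ramified at some prime outside any given finite set.
\end{Lemma}

\begin{Proof}
By duality for finite abelian groups, it suffices to show that every linear relation among the values of all the $\theta_\chi$ is satisfied by $\theta_{g,h}$. Passing to a direct sum, we may assume that $\theta_\chi(w,w')=0$ for all $\chi$, and must show that $\theta_{g,h}(w,w')=0$.

Since $s-1$ is invertible on $X^\vee$, we may choose the cocycle $w'$ with $w'(s)=0$. Regard $\alpha=\eps w\cup w'$ as a cocycle with values in $\mu_{p^\nu}(\eta)$. Taking $\chi=0$ and arbitrary $k_v\in\HH^0(F_v,Z(\eta))$, we see from local duality that $\alpha$ is trivial on $\Sigma$. It is trivial at all other places, where $w$ and $w'$ are unramified or zero. The module $Z(\eta)$ has no nonzero locally trivial classes in degree $1$, as its splitting field is cyclic. So $\alpha=db$ for some cochain $b$, by (PT2).

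Choose a finite set $\Sigma''\supset\Sigma$ such that $X$, $w$, $w'$ and $b$ are defined on $G_{\Sigma''}$. Let $c$ be $1$ or the commutator $[g,h]$. Choose $\q\notin\Sigma''$ with Frobenius $sc$ in a sufficiently large finite quotient of $G_{\Sigma''}$. Then $\q$ is silent, and $\HH^1_{\Sigma''}(\mu_{p^\nu}(\eta))$ vanishes at $\q$. By (PT1) there is a twist $\chi$, locally a coboundary on all of $\Sigma''$, totally ramified at $\q$ and unramified elsewhere.

We compute the invariants of the $2$-cocycle $w_1\cup w'-\chi\cup b$. At $v\in\Sigma''$ it is cohomologous to $e_v\cup w'$. So the invariants on $\Sigma$ add up to $\theta_\chi(w,w')=0$. The invariants at the other places different from $\q$ vanish, since the classes involved are unramified or zero. On the decomposition group at $\q$ the cocycle $w'$ is identically zero, and $b$ is an unramified character. So the invariant at $\q$ is a unit times $b(sc)$, and reciprocity gives $b(sc)=0$.

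Thus $b(s)=b(s[g,h])=0$. As $w$ and $w'$ vanish on $[g,h]$, the relation $db=\alpha$ gives
\[ 0=b([g,h])=\alpha(h,g)-\alpha(g,h)=-\theta_{g,h}(w,w')\,.\]

For the last claim, the case $c=1$ supplies infinitely many twists, each totally ramified at one prime and unramified elsewhere. Two of them, at new primes, have the same values on the given pairs. Add their difference to $\chi$.
\end{Proof}

\section{Weak approximation}
\label{WeakApproximation}

Let $\Lambda_j=(O/p^M)[x]/x^j$ and $\Lambda=\Lambda_d$. Suppose a twist $\chi_x$ has been chosen, and let $R$ be a quotient of $\Lambda$ which is free over $O/p^M$. Define
\[ \Sel(R)=\{w\in\HH^1_{S\cup Q}(N'_R)\;:\;w_v\in U_v\otimes R\ (v\in S),\ w(\Fr_\q)=0\ (\q\in Q)\}\,.\]
Thus $\Sel(\Lambda_1)=\cS$. We write $\cO R$ for $\cO\otimes_OR$, and $\xi'$ for the image of a class $\xi$ under $T\to T'$.

\begin{Theorem}
\label{Selmer}
Let $u_w\in A(K_w)$, for $w\in W$, satisfy $\sum q(u_w)=0$. There are a twist $\chi_x$, a class $\xi\in\HH^1_\Sigma(N_\Lambda)$ and a polynomial $\Phi\in\Z_p[x]$ such that
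\begin{enumerate}
\item $\xi$ restricts to $x[u_w]$ at $w\in W$, and to $0$ at the other places of $S$;
\item $\xi'$ lies in $\Sel(\Lambda)$ and generates a free $\cO\Lambda$-module;
\item $x\Phi\cdot\Sel(\Lambda)\subset\cO\Lambda\xi'$, and $\ord_p\Phi(0)$ is bounded.
\end{enumerate}
\end{Theorem}

Part (1) is exact, while part (3) allows a bounded error. We prepare for (3) first.

\subsection{Nondegenerate forms}
By lemma \ref{active}(2), the class $\xi_0'$ generates a free $\cO/p^M$-submodule of $\cS$. So $\cS=\cO\xi_0'\oplus\cS_1$, where $\cS_1$ is the sum of a free module $\cS_2$ of rank $4n$ and a module of bounded order. Call a bi-additive form on $\cS$ {\em good} if its restriction to $\cS_1\times\cS_1$ has left kernel killed by $p^{c_0}$, where $c_0$ is the constant in the next lemma.

\begin{Lemma}
\label{good}
There is a bounded $c_0$ with the following property. Let $D$ be a deformation, $\xi\in\HH^1_\Sigma(N_D)$ a lift of $\xi_0$, and $\theta$ any form on $\cS$. Then there are $g_i,h_i\in H_D$ with $\xi(g_i)=\xi(h_i)=0$ such that $\theta+\sum\theta_{g_i,h_i}$ is good.
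\end{Lemma}

\begin{Proof}
The image of the evaluation map $H_D\to\Hom_\cO(\cS,N')$ is a $G_F$-submodule, and no nonzero class vanishes on $H_D$. So this image generates $\Hom_\cO(\cS,N')$ over the matrix ring $\End_\cO(N'_O)$. The image of $\Z_p[G_F]$ has finite index in that ring, and the kernel of $N\to N'$ has bounded exponent. Hence there is a bounded $c$ such that, for any $y\in N'$ and any $\cO$-linear $l:\cS\to\cO/p^M$ killing $\xi_0'$, some $g\in H_D$ satisfies
\[ \xi_0(g)=0\quad\text{and}\quad w(g)=p^cl(w)y\ \text{ for all }w\in\cS\,.\]

We can even arrange that $\xi(g)=0$. Indeed, let $\gamma\in G_F$ map into the factor $Z^{r+1}$ of (\ref{product}), and let $h\in H_D$. The commutator $[\gamma,h]$ is killed by all $w\in\cS$, while $\xi([\gamma,h])=(\gamma-1)\xi(h)$. By lemma \ref{basic}(3), these values generate the kernel of $N_D\to N$.

Let $l_1,\dots,l_{4n}$ be the coordinates on $\cS_2$. Choose vectors $y_+,y_-$ in the two summands of $N'$ whose $\cO$-valued pairing is $1$. Let $g_i$ correspond to $(l_{2i-1},y_+)$ and $h_i$ to $(l_{2i},y_-)$. Then $\theta_0=\sum\theta_{g_i,h_i}$ is given by
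\[ \theta_0(w,w')=p^{2c}\lambda\Bigl(\sum_il_{2i-1}(w)l_{2i}(w')-l_{2i}(w)l_{2i-1}(w')\Bigr)\,,\]
which is $p^{2c}$ times a perfect form on $\cS_2$.

The rank $t$ of $\cS_2$ over $\Z/p^M$ is bounded. Lift the Gram matrices to $\Z_p$. The determinant of $\theta+k\theta_0$ on $\cS_2$ is a polynomial in $k$ of degree $t$, whose leading coefficient has valuation $2ct$. Taking its $t$-th difference, we find $0\le k\le t$ at which its valuation is at most $2ct+\ord_p(t!)$. For this $k$ the left kernel on $\cS_1$ has bounded exponent.
\end{Proof}

\subsection{Prescribing local classes}
The next proposition says that the reciprocity law (q3) is the only constraint on how a lift of $\xi_0$ can vary under twisting.

\begin{Proposition}
\label{lifting}
Let $D$ be a ring as in the definition of a deformation, with last variable $z\ne x$, and suppose twists have been chosen making $D_0=D/z$ a deformation. Let $\xi\in\HH^1_\Sigma(N_{D_0})$ lift $\xi_0$, let $t\in\cV(D)$ lift $\res\xi$, and suppose $q(t)=0$. Let $\theta$ be any form on $\cS$. Then there is a twist $\chi$ for the variable $z$, totally ramified at some prime outside any given finite set, such that
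\begin{enumerate}
\item $\xi$ lifts to a class in $\HH^1_\Sigma(N_D)$ with restriction $t$;
\item $\theta+\theta_\chi$ is good.
\end{enumerate}
\end{Proposition}

\begin{Proof}
The group $\cV(D)$ is graded by the degree in $z$. If $\bb$ is a monomial ideal of square zero and $e\in\cV(\bb)$, then (q1) and (q2) give
\begin{equation}
\label{tangent}
q(t'+e)=q(t')-B(t',e)\qquad\text{for all }t'\in\cV(D)\,.
\end{equation}
We use induction on the order of nilpotence of $z$, for all data at once.

{\em The case $z^2=0$.} Put $\bb=zD$ and write $t=\res\xi+e$ with $e\in\cV(\bb)$. By (\ref{tangent}), $B(\res\xi,e)=0$ in $\cC\otimes\bb$. We claim that the functional $w'\mapsto\sum(e_v,w')_v$ on $\HH^1_\Sigma(N_\bb^\vee)$ is a sum of functionals $\theta_{g,h}(z\xi,-)$ with $g,h\in H_{D_0}$. To prove this, suppose $w'$ is killed by all of the latter, so that
\[ \langle\eps z\xi(g),w'(h)\rangle=\langle\eps z\xi(h),w'(g)\rangle\qquad\text{for all }g,h\in H_{D_0}\,.\]
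As $\xi(H_{D_0})=N_{D_0}$, the equation $\xi(h)=0$ implies $w'(h)=0$. By lemma \ref{basic}(1), it follows that $w'=\Psi_*\xi$ for an equivariant map $\Psi:N_{D_0}\to N_\bb^\vee$.

The pairing $\beta'(a,b)=\langle a,\Psi b\rangle$ on $N_\bb\times N_{D_0}$ is equivariant and satisfies $\beta'(\eps za,b)=\beta'(\eps zb,a)$. We determine it using (\ref{product}). Invariance under $\Delta$ shows that it vanishes on summands of the same sign. Invariance under $\Delta\times Z^{r+1}$ and $\Gamma$ shows that on the summands of signs $(+,-)$ it is given by a functional on $(T\otimes T(-1))_\Gamma\otimes\bb$. Now use an element which fixes $T$ and interchanges $e_+$ and $e_-$. For $a,b\in T$ and $y\in D_0$ it gives
\[ \beta'(zyae_+,be_-)=\beta'(zyae_-,be_+)=-\beta'(zbe_+,yae_-)\,.\]
So the functional factors through $\cC\otimes\bb$, and $\beta'$ is its composite with $\beta$. Therefore $\sum(e_v,w')_v$ is the image of $B(\res\xi,e)=0$. This proves the claim.

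By lemma \ref{good} we may add further pairs $(g,h)$, which do not change the functional, so that $\theta+\sum\theta_{g,h}$ becomes good. Lemma \ref{firstorder} now gives a twist $\chi$ satisfying (2), such that $\theta_\chi(z\xi,w')=\sum(e_v,w')_v$ for all $w'$. So $\xi$ has a lift whose restriction differs from $t$ by an element of $\cV(\bb)$ orthogonal to $\HH^1_\Sigma(N_\bb^\vee)$. By (PT1) this element is global, and (1) follows.

{\em The inductive step.} Suppose $z^{j+1}=0$ with $j\ge2$, and that the proposition holds whenever $z^j=0$. Put $\bb=z^jD$ and
\[ \mathcal E=\{e\in\cV(\bb)\;:\;B(\res\xi,e)=0\}\,.\]
A solution modulo $z^j$ lifts to $D$, since it does so locally. Its restriction is $t+e$ for some $e\in\cV(\bb)$, and $e\in\mathcal E$ by (\ref{tangent}). We cannot control this error. We will instead prepare a correction for each of its finitely many possible values.

By induction there is an infinite sequence of twists solving the problem modulo $z^j$, each totally ramified at a new prime. Select from it distinct twists $\chi_a$, indexed by $a\in\mathcal E$, for which the forms $\theta_{\chi_a}$ on $\cS$ are all equal. Let $\xi_a$ be corresponding lifts to $D$, with $\res\xi_a=t+e_a$.

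Form a ring $D'$ from the variables of $D$ and new variables $z_a$, for $a\in\mathcal E$. Its relations are the products $z_az_b$ with $a\ne b$, and the monomials which vanish in $D$ after substituting $z$ for each $z_a$. Attach $\chi_a$ to $z_a$. Then $D'/z$ is a deformation, and it is the fiber product over $D_0$ of copies of $D$. The $\xi_a$ glue to a class $\xi^\sharp$ over $D'/z$.

If $\mu$ is a monomial of degree $j$ in $z_a$ and $z$, then $\mu D'\simeq\bb$. Write $e[\mu]\in\cV(D')$ for the element corresponding to $e\in\cV(\bb)$. Put
\[ t^\sharp=\res\xi^\sharp-\sum_{a\in\mathcal E}(e_a+a)[z_a^{j-1}z]\,.\]
By (\ref{tangent}), $q(t^\sharp)=0$. Apply the inductive hypothesis to $D'/z^j$, $\xi^\sharp$, $t^\sharp$ and the form $\theta+\theta_{\chi_a}$. We obtain a twist $\chi'$ for $z$ and, after lifting, a class over $D'$ with restriction $t^\sharp+b[z^j]$ for some $b\in\cV(\bb)$. Again $b\in\mathcal E$ by (\ref{tangent}).

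Now map $D'$ to $D$ by sending $z$ and $z_b$ to $z$, and the other $z_a$ to $0$. This gives a lift of $\xi$ for the twist $\chi=\chi_b+\chi'$. Its restriction is
\[ (t+e_b)-(e_b+b)+b=t\,.\]
The form $\theta+\theta_\chi$ is good, and $\chi$ is totally ramified at the new prime of $\chi'$.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{Selmer}]
A local class in $N$ or $N'$ which vanishes on $\Fr_\q$ for $\q\in Q$ has a {\em standard lift} to $\Lambda$. At $v\in S\cup P$ this is the constant lift. At $\q\in Q$ it is the cocycle with the same value on $\sigma_\q$ and value $0$ on $\Fr_\q$. This is a cocycle by the choice of $\nu$, because $\Fr_\q$ acts trivially and $\q$ splits in $F(\mu_{p^\nu})$. It is the only lift vanishing on $\Fr_\q$, up to coboundaries, since $\sigma_\q-1$ acts as $x$ times a unit.

Let $w,w'\in\cS$. Choose a lift of $w$ to $\HH^1_\Sigma(N'_{\Lambda_2})$, write its restriction as the standard lift plus $xe$, and consider $\sum(e_v,w')_v$. At $\q\in Q$ the class $e_\q$ is defined only up to classes vanishing on $\Fr_\q$, but these are orthogonal to $w'$ by (\ref{tame}). So we have defined a form on $\cS$. Call it $\theta_1$ when $\chi_x=0$; in general it is $\theta_1+\theta_{\chi_x}$. As the local conditions are isotropic,
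\begin{equation}
\label{kernel}
\text{the image of $\Sel(\Lambda_2)\to\cS$ lies in the left kernel of $\theta_1+\theta_{\chi_x}$.}
\end{equation}

Define $t\in\cV(\Lambda)$ to be $x[u_w]$ at $w\in W$, zero on the rest of $S$, and the standard lift of $\xi_0$ on $Q\cup P$. Then $t$ lifts $\res\xi_0$. By (q1) and (q2), $q(t)=x^2\sum q(u_w)=0$.

Suppose that for some twist $\chi_x$ and some $1\le j<d$ there is a lift of $\xi_0$ to $\Lambda_j$ with restriction $t$. Lift it to $\Lambda_{j+1}$. Its restriction is $t+x^je$ with $e\in\cV(\Lambda_1)$, and $B(\res\xi_0,e)=0$ by (\ref{tangent}). Apply proposition \ref{lifting} to the ring $(O/p^M)[x,z]/(x,z)^{j+1}$, the local class
\[ t+x^je-x^{j-1}ze \]
and the form $\theta_1+\theta_{\chi_x}$. Then set $z=x$. This replaces $\chi_x$ by $\chi_x+\chi$ and gives a lift to $\Lambda_{j+1}$ with restriction $t$. After $d-1$ steps we have a class $\xi$ with $\res\xi=t$, and $\theta_1+\theta_{\chi_x}$ is good. This proves (1) and shows that $\xi'\in\Sel(\Lambda)$.

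Since there are no invariants, multiplication by $x^{d-i}$ identifies $\Sel(\Lambda_i)$ with $\Sel(\Lambda)[x^i]$. In particular $x^{d-1}\xi'$ corresponds to $\xi_0'$, which gives (2). The ring $\cO\Lambda$ is self-injective, so $\Sel(\Lambda)=\cO\Lambda\xi'\oplus Y$ for some $Y$.

The group $(xY)[x]=x(Y[x^2])$ lies in the image of $\Sel(\Lambda_2)\to\cS$, as does $\cO\xi_0'$. By (\ref{kernel}) it is contained in $\cO\xi_0'\oplus\cS_1[p^{c_0}]$. It meets $\cO\xi_0'$ trivially, so its order is bounded. Let $Y^*$ be the Pontryagin dual of $xY$. Then $Y^*/xY^*$ has this same order, so the Fitting ideal of $Y^*$ over $\Z_p[x]$ contains a polynomial $\Phi$ whose constant term is this order. It kills $xY$, which proves (3).
\end{Proof}

\section{Application to zero-cycles}
\label{Applications}

\subsection{From Selmer classes to points}
Let $\psi=\chi_1+\chi_x$ be the cocycle in theorem \ref{Selmer}. We show that most layers of the extension it defines have Heegner points of infinite order.

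\begin{Lemma}
\label{Newton}
Let $O'$ be the ring of integers in a finite extension of $\Q_p$ of ramification index $e$, and let $\Theta\in O'[x]$ with $\Theta(0)\ne0$. For all but at most $e\ord_p\Theta(0)$ integers $j\ge1$, we have $\ord_p\Theta(\zeta-1)\le\ord_p\Theta(0)$ for all $\zeta$ of order $p^j$.
\end{Lemma}

\begin{Proof}
Unless $-\ord_p(\zeta-1)$ is a slope of the Newton polygon, a single term of $\Theta(\zeta-1)$ has least valuation, and the inequality holds. Each side of negative slope descends by at least $1/e$.
\end{Proof}

\begin{Proposition}
\label{Heegner}
For all $1\le j\le\nu$ outside a set whose size is bounded in terms of $M$ alone, the spaces $\HH^1_f(K,V_\iota\otimes\chi_0\zeta^\psi)$, for all $\iota$ and all $\zeta$ of order $p^j$, are lines spanned by points.
\end{Proposition}

\begin{Proof}
Fix $\iota$, the corresponding $f$ and $\varphi$, and a ring $O'$ as above containing $O$ and $\iota(O_E)$. After an isogeny we may assume that $O_E$ acts on $A_f$. For a finite adelic point $g$ of the quaternionic group, let $\varphi(g)\in A_f(K^{\rm ab})$ be the image of the translate of the CM point by $g$. The ideles of $K$ act on these points through the reciprocity map. Let $t$ run over representatives for the finite ideles of $K$ modulo $K^\times$, the ideles of $F$, and a small open compact subgroup which is maximal outside $S$. By the choice of $\varphi$, the element $y_0=\sum_t\varphi(t)\otimes\chi_0(t)$ is not torsion.

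The character $\psi$ ramifies only at primes $\q\notin S$ which split in $K$, and it does so tamely. At each of them identify $K_\q^\times$ with the diagonal torus, let $\varpi$ be a uniformizer, and put $\pi=\operatorname{diag}(\varpi,1)$. Let $g$ have component $\left(\begin{smallmatrix}1&1/\varpi\\0&1\end{smallmatrix}\right)$ at these primes and $1$ elsewhere. Let $b$ run over the products of matrices $\operatorname{diag}(b_\q,1)$, where $b_\q$ runs over the nonzero residues modulo $\q$. Consider
\[ y=\sum_{t,b}\varphi(tbg)\otimes\chi_0(t)[\psi(tb)]\in A_f(K^{\rm ab})\otimes_\iota O'[Z]\,.\]
Its specialization at $[1]\mapsto\zeta$ is a multiple of the component of the CM point $\varphi(g)$ for the character $\chi_0\zeta^\psi$.

The Hecke relation at $\q$ says that, for $g'$ diagonal at $\q$,
\[ \sum_{b_\q\ne0}\varphi\Bigl(g'\left(\begin{smallmatrix}1&b_\q/\varpi\\0&1\end{smallmatrix}\right)\Bigr)=a_\q\varphi(g'\pi^{-1})-\varphi(g'\pi^{-2})-\varphi(g')\,.\]
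So the specialization of $y$ at $\zeta=1$ is, up to a unit,
\[ \prod_\q\bigl(\iota(a_\q)-\chi_0(\Fr_\q)-\chi_0(\Fr_\q)^{-1}\bigr)\,y_0\,.\]
At a silent prime $\iota(a_\q)\equiv2$ modulo the maximal ideal, so the factor is a unit. The remaining factors are the $3n$ numbers in lemma \ref{active}(1).

Let $L=K(\chi_0,\psi)$, so that $\Gal(L/K)=\Delta\times Z$. The coefficients of $y$ lie in the eigenspace $\mathcal P$ of $\Delta$ in $A_f(L)\otimes_\iota O'$ which contains $y_0$. This is torsion free, as $\Delta$ acts trivially on $p$-power torsion. Hence $\mathcal P^Z$ is a direct summand of $\mathcal P$ over $O'$, and it does not depend on $\psi$. Fix a functional on $\mathcal P^Z$ which is nonzero on $y_0$, extend it to $\mathcal P$, and apply it to $y$. Writing $[1]=1+x$, we get a polynomial $\Theta$ with $\ord_p\Theta(0)$ bounded in terms of $M$ alone. The result follows from lemma \ref{Newton} and (N).
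\end{Proof}

Write $\omega_j=(1+x)^{p^j}-1$. We use two consecutive layers, because one would not suffice for the application to $p=2$.

\begin{Theorem}
\label{GW}
Let $u_w\in A(K_w)$, for $w\in W$, satisfy $\sum q(u_w)=0$, and let $m\ge1$. There are a cocycle $\psi$ as above and an integer $j\ge1$ with the following property. Put $R=O[x]/(\omega_{j+2}/\omega_j)$, $\rho=\chi_0(1+x)^\psi$ and $L=K(\rho)$. Then there is a class $\gamma\in\HH^1(F,N_R)$ such that
\begin{enumerate}
\item the restriction of $\gamma$ to $L$ is the Kummer image of a pair of points $\gamma_\pm\in(A(L)\otimes R(\rho^{\pm1}))^{\Gal(L/K)}$;
\item modulo $p^m$, $\gamma$ restricts to $x[u_w]$ at $w\in W$, and to $0$ on the rest of $S$.
\end{enumerate}
\end{Theorem}

\begin{Proof}
Take $M$ large compared with $m$ and the bounded constants below. The number of integers excluded by proposition \ref{Heegner}, or by lemma \ref{Newton} applied to $\Phi$, is bounded in terms of $M$. So we can fix $j_0$, before choosing $d$ and $\nu$, such that $[2,j_0]$ must contain two consecutive integers $j+1$, $j+2$ which are not excluded. Choose $d$ with $x^d\in(p^M,\omega_{j_0})$, then $\nu\ge j_0$, and apply theorem \ref{Selmer}.

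The ring $\bar R=R/p^M$ is a quotient $\Lambda/\mathfrak c$. Both $\Lambda$ and $\bar R$ are self-dual and free over $O/p^M$. So $\bar R$ is isomorphic to the annihilator $\Lambda[\mathfrak c]$, which is a direct summand of $\Lambda$ over $O/p^M$. This embeds $\Sel(\bar R)$ in $\Sel(\Lambda)[\mathfrak c]$ and carries $\cO\bar R\xi'$ onto $(\cO\Lambda\xi')[\mathfrak c]$. It follows that $\cO\bar R\xi'$ is free of rank one and contains $x\Phi\cdot\Sel(\bar R)$.

Let $\mathcal H=\HH^1_f(F,N'_R)$. This is a saturated submodule of a torsion free group, so $\mathcal H/p^M$ injects into $\HH^1(F,N'_{\bar R})$. By proposition \ref{Heegner} it has the same $\Z_p$-rank as $\cO R$. The image of $x\mathcal H$ lies in $\Sel(\bar R)$. Indeed, the conditions on $S$ hold by definition. At $\q\in Q$ inertia has no invariants in $N'_R$ and its coinvariants are killed by $x$, so $x$ kills $\HH^1(F_\q,N'_R)$. At the remaining primes all classes are unramified or zero.

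The element $x^2\Phi$ divides a bounded power of $p$ modulo each of the two cyclotomic factors of $\omega_{j+2}/\omega_j$. Multiplying the two congruences shows that it divides a bounded power $p^c$ in $R$. Therefore
\[ p^c\mathcal H/p^M\mathcal H\subset(\cO\bar R\xi')[p^{M-c}]=p^c\cO\bar R\xi'\,.\]
The two sides have the same order, so they are equal. Hence some $\gamma\in\mathcal H$ is congruent to $\xi'$ modulo $p^{M-c}$.

We may assume $p^{M-c}T'\subset p^mT$. Then $\gamma$ and $\xi$ have the same image in $\HH^1(F,N'_R/p^mN_R)$. As $N'_R/N_R$ has no invariants, it follows that $\gamma\in\HH^1(F,N_R)$ and that $\gamma\equiv\xi$ modulo $p^m$. This is (2). By proposition \ref{Heegner} a multiple of $\gamma$ comes from points. So does $\gamma$ itself, because $A(L)\otimes\Z_p$ is saturated in $\HH^1(L,T)$.
\end{Proof}

Theorem \ref{points} follows by specializing $1+x$ in $\gamma_+$ to a root of unity of order $p^{j+2}$. The local identifications at $W$ multiply $\gamma_+$ by values of $\rho$, and these are absorbed in the choice of a place above each $w$.

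\subsection{Weak approximation for symbols}

\begin{Proposition}
\label{symbolF}
Under the hypotheses of theorem \ref{GW}, there is an element of $\cM(F;A,A)$ which is a norm from $K$, is congruent modulo $p^m$ to $\{u_w,\tau u_w\}_{K_w/F_w}$ at each $w\in W$, and is divisible by $p^m$ at all other finite places.
\end{Proposition}

\begin{Proof}
Write $\Gal(L/K)=\Delta\times G$. Multiplication by $\omega_j$ embeds $R$ in $O[x]/\omega_{j+2}=O[G]$. Let $\alpha\in A(L)\otimes O$ be $|\Delta|^{-1}$ times the coefficient of the identity in $\omega_j\gamma_+$. The invariance of $\gamma_\pm$ means that
\[ \omega_j\gamma_+=\sum_{\sigma\in\Gal(L/K)}\sigma\alpha\otimes\rho(\sigma)\,,\qquad\sigma\gamma_-=\rho(\sigma)\gamma_-\,.\]
Consider $\{\alpha,\gamma_-\}_{L/F}\in\cM(F;A,A)\otimes R$. A prime $w\in W$ splits completely in $L/K$, so the localization at $w$ is
\[ \sum_\sigma\{\sigma\alpha,\sigma\gamma_-\}_{K_w/F_w}=\{\omega_j\gamma_+,\gamma_-\}_{K_w/F_w}\equiv\{u_w,\tau u_w\}_{K_w/F_w}\otimes\omega_jx^2\,.\]
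Here the local identification multiplies $\gamma_+$ and $\gamma_-$ by inverse units, which cancel. Above the other finite places of $S$, the point $\gamma_-$ is divisible by $p^m$. Outside $S$ the local groups are $p$-divisible.

Since $p^j+2<p^{j+2}-p^j$, the element $\omega_jx^2$ is nonzero in $R/p$. Apply a $\Z_p$-linear map $R\to\Z_p$ sending it to $1$, and reduce modulo $p^m$.
\end{Proof}

We now let the fields vary.

\begin{Lemma}
\label{fields}
Let $B/\Q$ be an abelian variety. Suppose given finitely many nonarchimedean local fields $k_i$ of characteristic zero and points $c_i\in B(k_i)$. There are a totally real field $F$ of odd degree, linearly disjoint from $\Q(A[p^\infty])$, distinct places $w_i$ with $F_{w_i}\simeq k_i$, and a point of $B(F)$ arbitrarily close to $c_i$ at each $w_i$.
\end{Lemma}

\begin{Proof}
Lift the $c_i$ to distinct closed points of $B\times\mathbb P^2$, over the relevant fields $\Q_v$, with residue fields $k_i$. Fix a rational point $o$ different from these. Apply Bertini's theorem over each $\Q_v$ and approximate the resulting equations. This gives a curve $Y\subset B\times\mathbb P^2$ over $\Q$ which passes through $o$ and through nearby closed points with the same residue fields.

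For $n$ large and odd, consider the following open conditions on a member of the linear system $|no|$.
\begin{enumerate}
\item At each relevant $v$ it is reduced, and contains closed points near the given ones with the same residue fields.
\item Over $\R$ it consists of $n$ distinct real points.
\item At a large auxiliary prime it is a single totally ramified point.
\end{enumerate}
Condition (1) can be met by Bertini's theorem. For (3), take a function with polar divisor $no$ and its fiber over the inverse of the prime. This is defined by an Eisenstein polynomial.

For (2), let $I\subset Y(\R)$ be an open arc through $o$. The map from $I^g$ to the identity component of the real Jacobian, where $g$ is the genus, is somewhere a local diffeomorphism. A nonempty open subset of a compact connected group has an iterated sumset equal to the whole group. So for large $n$ the map on $I^n$ is a submersion at some point of its fiber over $0$. The totally real members of $|no|$ therefore form a set of full dimension $n-g$, and this set contains reduced members.

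By weak approximation some rational member satisfies all three conditions. Take $F$ to be its residue field. The linear disjointness follows from (3).
\end{Proof}

Let $B_3,\dots,B_r$ be any abelian varieties over $\Q$, with $r\ge2$, and write $\cM(k)=\cM(k;A,A,B_3,\dots,B_r)$. Let $z\mapsto z^t$ interchange the first two entries. Call a symbol $\{a,b,c_3,\dots,c_r\}_{k''/\Q_v}$ {\em inert} if $k''$ is an unramified quadratic extension of a field $k'\supset\Q_v$ over which the $c_i$ are defined. Twice any symbol is inert. So is any symbol in which $a$ or $b$ lies in a factor of $A$ with good reduction at $v$, by the projection formula.

\begin{Theorem}
\label{symbols}
For each prime $v$ let $z_v\in\cM(\Q_v)$, with $z_v=0$ for almost all $v$. If $r=2$, assume $\sum s_v(z_v)=0$. If $p=2$, assume each $z_v$ is a sum of inert symbols. Then for every $m$ there is $z\in\cM(\Q)$ with $z\equiv z_v+z_v^t$ modulo $p^m$ at all primes $v$.
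\end{Theorem}

\begin{Proof}
If $p$ is odd, multiply the $z_v$ by an even integer congruent to $1$ modulo $p^m$. So in all cases we may assume that they are sums of inert symbols. Let $e$ be a multiple of $p^m$ which kills the torsion of $\cC$. To a pair $a,b\in A(k'')$ attach a {\em packet} of $4e$ points of $A(k'')$: the points $a+\tau b$ and $0$ once each, and the points $a$ and $\tau b$ each $2e-1$ times. Summing over the packet and using (\ref{polar}), we find
\begin{align*}
\sum q(u)&=-[\delta a\cup\delta b]\,,\\
\sum\{u,\tau u\}_{k''/k'}&\equiv\{a,b\}_{k''/k'}+\{b,a\}_{k''/k'}\pmod{p^m}\,.
\end{align*}

Suppose $r=2$, and take one packet for each symbol occurring in the $z_v$. By lemma \ref{fields} there is a field $F$ with one place for each member of each packet, the completion being the corresponding $k'$. Let $W$ be the set of these places. Choose a totally imaginary quadratic extension $K/F$ which is inert at $W$, split at all other places above the bad primes of $A$, and ramified above some good prime other than $p$. The inert places dividing $\mathfrak N_f$ come in sets of even size with isomorphic completions. So $\eta(\mathfrak N_f)=1$, and $K/F$ is admissible. We have $\sum q(u_w)=0$ by hypothesis. Take $z$ to be the norm to $\Q$ of the element in proposition \ref{symbolF}.

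Suppose $r\ge3$. It suffices to treat a single inert symbol $\{a,b,c_3,\dots,c_r\}$. Take the two packets attached to $(a,b)$ and $(-a,b)$, so that again $\sum q(u)=0$. Choose $F$ and $K$ as before, together with points of the $B_i(F)$ which modulo $p^m$ are $c_i$ at the places of the first packet and $0$ at those of the second. Multiply the element in proposition \ref{symbolF} by these points and take the norm to $\Q$.
\end{Proof}

\subsection{The conjecture on zero-cycles}
Let $Y=C_1\times\dots\times C_n$ be a product of pointed curves. Projecting each factor to its base point gives commuting idempotents, and so a decomposition
\[ \CH_0(Y_k)=\bigoplus_{I\subset\{1,\dots,n\}}\cT_I(k)\,.\]
Here $\cT_\emptyset=\Z$, $\cT_{\{i\}}=J_i$, and $\cT(Y)$ is the sum over $|I|\ge2$. Exterior products of divisors of degree zero give a surjection $\cM(k;(J_i)_{i\in I})\to\cT_I(k)$; see \cite{RS}. The projectors are linear combinations of morphisms $Y\to Y$. So if a family of local cycles is orthogonal to $\Br(Y)$, then so are its components.

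\begin{Proposition}
\label{component}
Suppose $1,2\in I$, and let $z\in\prod_v\widehat{\cT_I}(\Q_v)$ be orthogonal to $\Br(Y)[p^\infty]$. Then $z$ comes from $\widehat{\cT_I}(\Q)$ in each of the following cases.
\begin{enumerate}
\item $J_1\times J_2$ is modular and multiplicity free. If $p=2$, assume also that at each prime $J_1$ or $J_2$ has good reduction, and that $J_1(\R)$ or $J_2(\R)$ is connected.
\item $p$ is odd, $C_1=C_2$, the Jacobian $J_1$ is modular and multiplicity free, and $z^t=z$.
\end{enumerate}
\end{Proposition}

\begin{Proof}
The factor at the real place is zero. Indeed, it is killed by $2$, and if $J_i(\R)$ is connected then its points are norms from $\C$. The factors at almost all primes are zero as well. Let $\cZ$ be the product of the finitely many others.

Suppose $|I|=2$. Pulling back multiplication by $p^m$ on $J_i$ gives a class $\delta_i\in\HH^1(C_i,J_i[p^m])$. Each equivariant pairing $\phi:J_1[p^m]\times J_2[p^m]\to\mu_{p^m}$ then gives a Brauer class $\phi(\delta_1\cup\delta_2)$ on $Y$, whose value on $\{a,b\}$ is $\inv\phi(\delta a\cup\delta b)$. These pairings, for all $m$, detect the coinvariants of $T_pJ_1\otimes T_pJ_2(-1)$. So $s=\sum s_v$ factors through $\cZ$, and it kills $z$ and all global cycles. Its image is finite, say killed by $p^c$. If $|I|\ge3$, put $s=0$ and $c=0$.

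Let $\cZ^0$ be the kernel of $s$ in case (1), and the part of this kernel fixed by $t$ in case (2). For $m>c$, any element of $\cZ^0$ is congruent modulo $p^m$ to a family of sums of symbols killed by $s$. We claim that it is congruent modulo $p^m$ to a global element lying in $\cZ^0$. In case (1), apply theorem \ref{symbols} with $A=J_1\times J_2$, and project the first entry to $J_1$ and the second to $J_2$. This kills the transposed term. In case (2), apply it with $A=J_1$, then symmetrize and divide by $4$.

Since $\cZ^0\cap p^{c+1}\cZ\subset p\cZ^0$, we can write $z=g_0+pz_1$ with $g_0$ global and $z_1\in\cZ^0$. Repeating this, we obtain a series $\sum p^ig_i$ which converges in $\widehat{\cT_I}(\Q)$ and maps to $z$.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{main}]
Parts (1) and (2) follow by applying proposition \ref{component}(1) to each $I$ with $|I|\ge2$. For (3) it remains to treat the components with $|I|\le1$. These are covered by the exactness of $(E_p)$ for the curves $C_i$. That follows from class field theory and the Cassels-Tate sequence when $\Sha(J_i/\Q)[p^\infty]$ is finite (see \cite{Saito,Wittenberg} and \cite[I.6]{ADT}).
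\end{Proof}

\begin{Proof}[Proof of Theorem \ref{modularcurves}]
The cusps are rational points. All forms of weight $2$ and prime level are new, so $\prod J_0(N_i)$ is multiplicity free. The variety $J_0(N_i)$ has good reduction outside $N_i$, and its group of real points is connected \cite{Merel}. So theorem \ref{main} applies for every $p$. If the analytic ranks are at most one, the Tate-Shafarevich groups are finite by the theorems of Gross-Zagier and Kolyvagin-Logach\"ev \cite{KL}. For the levels $23$ and $29$ the curves have genus $2$ and the analytic ranks are zero \cite{Mazur}.
\end{Proof}

\begin{Proof}[Proof of Theorem \ref{others}]
Let $\pi:C^n\to\Sym^nC$ be the quotient map, and let $z$ be a family in the completed Albanese kernels which is orthogonal to the Brauer group. Then $\pi^*z$ is symmetric, and by corestriction it is orthogonal to $\Br(C^n)[p^\infty]$. Its components with $|I|=1$ are equal and add up to zero, so they vanish. By proposition \ref{component}(2), $\pi^*z$ is global. So is $z=\pi_*\pi^*z/n!$. The complex $(E'_p)$ is a birational invariant and $J$ is birational to $\Sym^gC$. This proves (1).

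For (2), let $B$ be the abelian surface in question. The complex $(E'_p)$ is exact for $B$, by (1) or by theorem \ref{main} and the modularity of elliptic curves. A blow-up of $B$ is a double cover of the Kummer surface. Take a family on the Kummer surface orthogonal to the Brauer group. Its local degrees agree, so after subtracting a multiple of a rational point we may assume that they are zero. Its pullback is invariant under $-1$, and so lies in the Albanese kernel. The pullback is therefore global. Push it forward and divide by $2$.
\end{Proof}

\begin{Remark}
The cycles obtained in this way need not come from rational points. Take $X=X_0(11)\times X_0(23)$ and $p=5$. Over $\Q_{11}$ the first curve is a Tate curve whose parameter is a fifth power, and $J_0(23)(\F_{11})$ has order $220$. Let $a$ be the image of $11$ under the Tate uniformization, and let $b\in J_0(23)(\Q_{11})$ be a point not divisible by $5$. Then $\delta a\cup\delta b$ is nonzero modulo $5$. The target of $s$ is zero, since the composition factors of $J_0(11)[5]$ have dimension $1$ and those of $J_0(23)[5]$ have dimension $2$ \cite{Mazur}. So the proof of proposition \ref{component} shows that $\cT(X)$ surjects onto $\Z/5\Z$. On the other hand, the two Mordell-Weil groups have orders $5$ and $11$, so every symbol formed from rational points is zero.
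\end{Remark}

\end{document}
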